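# Massey products of theta forms and the Beilinson regulator of Shimura varieties of unitary type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct elements in $K_1$ of $X\times A^m$, where $X$ is a compact unitary Shimura variety of any dimension $d\ge3$ and $A$ is a CM factor of its Albanese variety. They are Massey products of theta one-forms. We show that their regulators span each Hodge component of the generic part of $H^d(X)$. Under a local condition this holds over the reflex field, at all Archimedean places at once. This is the existence part of Beilinson's conjecture at the near-central point for a family of twisted standard motives of unbounded rank. The main tool is an extension theorem of Hartogs type for functions on CM points.

## 1. Introduction

Let $E/F$ be a CM extension with $e=[F:\mathbb Q]\ge2$, let $\mathbb V$ be a totally positive incoherent Hermitian space over $\mathbb A_E$ of rank $n=d+1$, and put $G=\mathrm U(\mathbb V_f)$. For neat compact open $K\subset G$ these data define a smooth projective Shimura variety $X_K$ over $E$. Its complex points along an embedding $\sigma$ of $E$ are
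$$X_{K,\sigma}=\mathrm U(V^\sigma)(F)\backslash \mathbb D\times G/K .$$
Here $\mathbb D$ is the complex $d$-ball, and $V^\sigma$ is the global space obtained from $\mathbb V$ by changing the signature at $\sigma$ to $(d,1)$.

Kudla's program relates cycles on these varieties, and on their orthogonal relatives, to derivatives of $L$-functions. Bruinier, Burgos and Kühn [BBK] and Hörmann [Hö] compute heights by trivializing a line bundle with a Borcherds product and integrating the logarithm of its norm against an invariant form. Integrating such logarithms against *arbitrary* harmonic forms leads from heights to regulators.

For a smooth projective $Y/E$ and a CM type $\Phi$, the regulator in question is
$$\operatorname{reg}:\ \mathrm{CH}^{p+1}(Y,1)\otimes\mathbb C\longrightarrow\bigoplus_{\sigma\in\Phi}H^{p,p}(Y_\sigma).$$
Let $\mathsf M$ be a summand of $h^{2p}(Y)$ without Tate classes. The dimension of the $\mathsf M$-part of the target is the order of vanishing of $L(\mathsf M,s)$ at $s=p$ predicted by the functional equation. Beilinson [Be] conjectures:

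- **(B1)** The regulator maps onto the $\mathsf M$-part.
- **(B2)** The classes that extend to an integral model give a rational structure on it.
- **(B3)** The determinant of this structure gives the leading coefficient of $L(\mathsf M,s)$ at $s=p$.

Statement (B1) is known as the Hodge-$\mathcal D$-conjecture. It fails for general complex varieties [MS]. The classical constructions on Shimura varieties use units on modular curves and concern motives of small rank: see [Be] for products of modular curves, [Ra] for Hilbert modular surfaces, and [PS], [Sh] for Picard modular surfaces. Ma [Ma] builds higher Chow cycles from Borcherds products in all dimensions. We know of no published surjectivity theorem for standard motives of unbounded rank.

To state our result, let $\mu$ be a conjugate symplectic Hecke character of $E$ of weight one. Liu [L2] attaches to it an abelian variety $A/E$ with complex multiplication by a field $M\subset\mathbb C$. Let $\eta_\sigma$ span the line in $H^1(A_\sigma,\mathbb C)$ on which $M$ acts through its inclusion in $\mathbb C$. Let $\Phi$ be the set of $\sigma$ for which $\eta_\sigma$ is holomorphic; it is a CM type.

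**Main Theorem 7.1.** *Let $n\ge4$, let $p\ge q\ge0$ with $p+q=d$, and put $m=p-q$. Let $\pi$ be an irreducible admissible representation of $G$ such that*

*(a) $\pi$ has a weak base change to $\mathrm{GL}_n(\mathbb A_E)$ which is an isobaric sum of unitary cuspidal representations;*

*(b) for some finite place $v$ of $F$ not split in $E$, $\pi_v$ is not a theta lift, for the splitting character $\mu^m$, from a space of dimension $n-1$.*

*Then the following hold.*

1. *The Massey products of one-forms (2.4) project onto $\bigoplus_{\sigma\in\Phi}\varinjlim_K H^{p,q}_{\rm prim}(X_{K,\sigma})[\pi]$.*
2. *For every $K$, the regulator followed by the projection is a surjection*
$$\mathrm{CH}^{p+1}(X_K\times A^m,1)\otimes\mathbb C\longrightarrow\bigoplus_{\sigma\in\Phi}H^{p,q}_{\rm prim}(X_{K,\sigma})[\pi]\otimes\bar\eta_\sigma^{\boxtimes m}.$$
3. *Assuming only (a), $\mathrm{CH}^{p+1}((X_K\times A^m)_{\bar E},1)\otimes\mathbb C$ maps onto each single summand on the right.*

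The target in 2. is the whole Deligne cohomology of $h^d_{\rm prim}(X_K)[\pi]\otimes\mathsf N^{\otimes m}$, where $\mathsf N\subset h^1(A)$ is the rank one motive spanned by $\bar\eta$. So 2. is (B1) for this twisted standard motive. Conjugating $\mu$ replaces $\Phi$ by $\bar\Phi$ and gives the components with $p<q$. Thus every Hodge component is reached, including the holomorphic $d$-forms, and $d$ may be odd. We do not prove (B2) or (B3).

The method is as follows. Suppose a harmonic form $\omega$ annihilates all Massey products. Then there is a function on the framed CM points of a unitary group of rank $n+1$ which, along every sub-Shimura variety of type $\mathrm U(1,1)$, is a $\bar\partial$-primitive of the theta lift of $\omega$. This function comes from linear algebra and has no evident continuity. We show that it is nevertheless smooth and of moderate growth. The theta lift is then both exact and harmonic, hence zero, contrary to the Rallis inner product formula.

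Several ideas come from elsewhere. The factorization of theta forms into one-forms is taken from [BMM]. Massey products of this kind appear in [De] and [AT]. The extension theorem is an analogue for CM points of the automatic convergence of formal Fourier–Jacobi series [BR]. Its first step follows the reduction-theoretic approach of Pollack [Po], with the reduction scheme of [LLL]. A link between regulators and coherent cohomology of degree one is suggested by [HP].

In section 2 we recall the Albanese variety and define the Massey products. In section 3 we show that they are regulators. In section 4 the extension theorem is proven. In sections 5 and 6 we study the theta forms and the theta lift. In section 7 the Main Theorem is proven. An appendix contains a lemma on Hermitian lattices.

## 2. The Albanese variety and Massey products

**2.1.** We write $X$ and $X_\sigma$ for the towers. Their forms, cohomology and Picard groups are direct limits over $K$, and integrals are normalized to be independent of $K$.

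An oscillator representation $\omega(\mu',\varepsilon,\chi)$ of $G$ is the quotient with unitary central character $\chi$ of the Weil representation attached to a skew-Hermitian line $\varepsilon$ and a splitting character $\mu'$. It is irreducible. At a split place it is induced from a unitary character of $\mathrm{GL}_1\times\mathrm{GL}_{n-1}$.

**Theorem 2.2** (Liu [L2, section 4 and appendix D]). *For $n\ge3$, $H^1(X_\sigma,\mathbb C)$ is a multiplicity free sum of oscillator representations with $\mu'$ of weight one. The module $\varinjlim_K\operatorname{Hom}_E(\operatorname{Alb}X_K,A)_{\mathbb Q}\otimes_M\mathbb C$ is the sum of those with $\mu'=\mu$. The lines occurring for $\mu$ are the multiples of the totally positive Hermitian lines by a fixed purely imaginary element of $E$.*

We use this element throughout to pass from Hermitian to skew-Hermitian spaces.

**2.3.** Fix a polarization of $A$ inducing complex conjugation on $M$. Let $\bar{\mathcal P}$ be the resulting rigidified Poincaré bundle on $A\times A$, with its canonical metric. Its curvature at $\sigma$ is a sum of terms indexed by the embeddings of $M$. One of them is $\eta_\sigma\boxtimes\eta'_\sigma$, where $\eta'_\sigma$ is a non-zero multiple of $\bar\eta_\sigma$.

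For $Y/E$ smooth and projective, let $H^+(Y)$ and $H^-(Y)$ be the summands of $\operatorname{Mor}_E(Y,A)\otimes\mathbb C$ on which $M$ acts by the inclusion and by its conjugate. For $\alpha\in H^+(Y)$ and $\beta\in H^-(Y)$ put $\alpha_\sigma=\alpha^*\eta_\sigma$ and $\beta_\sigma=\beta^*\eta'_\sigma$. This extends to a homomorphism $\xi\mapsto\xi_\sigma$ from $\bigwedge(H^+(Y)\oplus H^-(Y))$ to closed forms on $Y_\sigma$. Pulling back $\bar{\mathcal P}$ is biadditive, and so gives a linear map
$$\hat\ell:H^+(Y)\otimes H^-(Y)\to\widehat{\operatorname{Pic}}(Y)\otimes\mathbb C .$$
The curvature of $\hat\ell(r)$ is $(r_\sigma)_\sigma$. We write $\ell(r)$ for its image in $\operatorname{Pic}(Y)\otimes\mathbb C$.

Call $f\in\operatorname{Mor}_E(X_K,A)\otimes\mathbb Q$ *normalized* if, on every geometric component, the zero-cycle $f_*(c_1(\Omega^d)^d)$ has sum $0$ in $A(\bar E)\otimes\mathbb Q$. Each element of $\operatorname{Hom}_E(\operatorname{Alb}X_K,A)_{\mathbb Q}$ comes from a unique normalized map. Normalization is compatible with $M$, with $G$, and with change of level.

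Let $H^\pm\subset\varinjlim H^\pm(X_K)$ be the parts spanned by normalized maps. By Theorem 2.2, $\alpha\mapsto\alpha_\sigma$ identifies $H^+$ with the $\mu$-part of $H^1(X_\sigma,\mathbb C)$, and similarly $H^-$ with its complex conjugate. Put
$$\mathcal E^{p,q}=\textstyle\bigwedge^pH^+\otimes\bigwedge^qH^-\subset\bigwedge(H^+\oplus H^-).$$

**Definition 2.4.** A **relation** is a pair $(r,u)$, where $r\in\mathcal E^{1,1}$ satisfies $\ell(r)=0$ and $u=(u_\sigma)_{\sigma\in\Phi}$ consists of smooth functions with $\partial\bar\partial u_\sigma=r_\sigma$. A **Massey product** of type $(p,q)$ is a tuple
$$\Big(\sum_ku_{k,\sigma}\,\xi_{k,\sigma}\Big)_{\sigma\in\Phi},$$
where the $(r_k,u_k)$ are relations, $\xi_k\in\mathcal E^{p,q}$, and $\sum_kr_k\wedge\xi_k=0$ in $\mathcal E^{p+1,q+1}$.

Massey products are $\partial\bar\partial$-closed and form a $G$-stable vector space. The class of a Massey product in $\bigoplus_\sigma H^{p,q}(X_\sigma)$ is its harmonic part.

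**Lemma 2.5.** *Let $B^\pm\subset H^\pm$ be non-zero $G$-submodules. There are $\alpha\in B^+$ and $\beta\in B^-$ such that $\alpha_\sigma\wedge\beta_\sigma$ is not exact.*

*Proof.* The values of a non-zero $G$-stable space of holomorphic one-forms span a family of subspaces of the cotangent spaces of $\mathbb D$. This family is invariant under the dense group $\mathrm U(V^\sigma)(F)$. It is therefore a homogeneous subbundle, and hence the whole cotangent bundle. Since $d\ge2$, we can choose $\alpha,\beta$ with $\alpha_\sigma\wedge\bar\beta_\sigma\neq0$. Then $\alpha_\sigma\wedge\beta_\sigma\wedge\bar\alpha_\sigma\wedge\bar\beta_\sigma$ has non-zero integral against the $(d-2)$-th power of the Kähler form. ∎

## 3. Massey products and Arakelov geometry

**3.1.** We use arithmetic Chow groups of varieties over the field $E$, with rational coefficients. No integral models are needed. By [GS, 3.3.5 and 3.5] there is an exact sequence
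$$\mathrm{CH}^{p+1}(Y,1)_{\mathbb Q}\to\widetilde A^{p,p}(Y)\xrightarrow{\ \mathsf a\ }\widehat{\mathrm{CH}}{}^{p+1}(Y)\to\mathrm{CH}^{p+1}(Y)_{\mathbb Q}. \tag{1}$$
The first map is a non-zero multiple of the regulator, whose values are regarded as harmonic forms. Moreover $\mathsf a(\nu)\cdot z=\mathsf a(\nu\wedge\operatorname{curv}z)$. Tensor products with $\mathbb C$ are taken over $\mathbb Q$.

**Lemma 3.2.** *The map $\hat\ell$ extends to a ring homomorphism*
$$\hat\ell:\ \bigoplus_k\textstyle\bigwedge^kH^+(Y)\otimes\bigwedge^kH^-(Y)\to\widehat{\mathrm{CH}}{}^*(Y)\otimes\mathbb C .$$

*Proof.* It suffices to show that $\hat\ell(\alpha\otimes\beta)\hat\ell(\alpha'\otimes\beta')+\hat\ell(\alpha\otimes\beta')\hat\ell(\alpha'\otimes\beta)=0$. By multilinearity and pullback we may assume that $Y=A^4$ and that the four arguments are components of the four projections. The identity then holds in cohomology.

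So let $z$ be a homogeneous quadratic polynomial, with rational coefficients, in canonically metrized rigidified symmetric line bundles on an abelian variety, and assume $z$ is cohomologically trivial. We have to show $z=0$.

The subring of the rational Chow ring generated by symmetric divisors injects into cohomology [OS], [An]. The curvature of $z$ is invariant and exact, hence zero. So $z=\mathsf a(\nu)$ with $\nu$ harmonic of type $(1,1)$. Now $[2]^*z=16z$, whereas $[2]^*\mathsf a(\nu)=4\,\mathsf a(\nu)$. Hence $z=0$. ∎

**Theorem 3.3.** *Let $\nu$ be a Massey product of type $(p,q)$ with $m=p-q\ge0$. For small $K$, the class of $(\nu_\sigma\wedge\eta_\sigma'^{\,\boxtimes m})_\sigma$ lies in the image of $\operatorname{reg}$ for $Y=X_K\times A^m$.*

*Proof.* Take $K$ such that all data in Definition 2.4 have level $K$. Since $\ell(r_k)=0$, we have $\hat\ell(r_k)=\mathsf a(\tilde u_k)$ for some $\tilde u_k\in\widetilde A^{0,0}(X_K)\otimes\mathbb C$. Up to a universal factor, the complex function defined by $\tilde u_k$ differs from $u_k$ by a locally constant function.

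The components of $\coprod_{\sigma\in\Phi}X_{K,\sigma}$ correspond to the Archimedean places of $\mathcal O(X_K)$, which is a product of number fields. So the locally constant functions are spanned by the $\log|c|$ with $c\in\mathcal O(X_K)^\times$, and these lie in the kernel of $\mathsf a$. We may therefore assume that the difference is zero.

Let $\beta\in\bigwedge^mH^-(Y)$ be the product of the $H^-$-components of the $m$ projections $Y\to A$. By Lemma 3.2,
$$\mathsf a\Big(\sum_k\tilde u_k\operatorname{curv}\hat\ell(\xi_k\wedge\beta)\Big)=\hat\ell\Big(\sum_kr_k\wedge\xi_k\wedge\beta\Big)=0 .$$
Now apply (1), tensored with $\mathbb C$. ∎

## 4. An extension principle for functions on frames

**4.1.** Let $W$ be a Hermitian space over $E$ of signature $(a,b)$ at every $\sigma\in\Phi$. Put $s=a+b$ and $W_\infty=W\otimes_{\mathbb Q}\mathbb R$.

A **frame** is an orthogonal $E_\infty$-basis $g=(g_1,\dots,g_s)$ of $W_\infty$ with $(g_i,g_i)=1$ for $i\le a$ and $(g_i,g_i)=-1$ for $i>a$. It is **rational** if each $E_\infty g_i$ is spanned by an $E$-line $L_i\subset W$. Rational frames are dense in the space $\mathcal F$ of all frames.

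The group $\mathbf H=\mathrm U(a,b)^\Phi$ acts simply transitively on $\mathcal F$ from the right. We give $\mathcal F$ a Riemannian metric invariant under $\mathrm U(W_\infty)$. Let $T\subset\mathbf H$ be the diagonal torus. For $i\le a<j$, let $\mathbf H_{ij}\cong\mathrm U(1,1)^\Phi$ be the subgroup moving only $g_i$ and $g_j$. Let $D^\sigma_{ij}$ be the complex vector field given by the matrix unit $E_{ji}$ in the factor $\sigma$. Its conjugate $\bar D^\sigma_{ij}$ is given by $E_{ij}$.

A frame $g$ determines a positive definite majorant of the real form $\operatorname{tr}_{E/\mathbb Q}(\cdot,\cdot)$, and hence covolumes $\operatorname{vol}_g$ of lattices in subspaces. For a subspace spanned by vectors of $g$, this is the covolume with respect to the trace form itself. If $W_0$ has signature $(1,1)$, $\Lambda_0\subset W_0$ is an $\mathcal O_E$-lattice, and $h$ is a frame of $W_0$, put
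$$\lambda(h)=\min_L\ \operatorname{vol}_h(\Lambda_0\cap L)\big/\operatorname{vol}(\Lambda_0)^{1/2},$$
where $L$ runs over all $E$-lines in $W_0$. By Minkowski's theorem, $\lambda$ is bounded above in terms of $E$. Changing $\Lambda_0$ changes $\lambda$ by a bounded factor. For rational $g$ we identify $g\mathbf H_{ij}$ with the space of frames of $L_i\oplus L_j$.

**Theorem 4.2.** *Let $a,b\ge1$. Let $\Gamma\subset\mathrm U(W)(F)$ be an arithmetic group, $\chi$ a unitary character of $T$, and $\Psi^\sigma_{ij}$ bounded smooth functions on $\mathcal F$. Let $f$ be a function on the rational frames with $f(\gamma gt)=\chi(t)f(g)$ for $\gamma\in\Gamma$, $t\in T$. Assume that for every rational $g$ and all $i\le a<j$, the function $f$ extends to a smooth function on $g\mathbf H_{ij}$ with*

*(E1) $D^\sigma_{ij}f=\Psi^\sigma_{ij}$ for all $\sigma\in\Phi$;*

*(E2) $f=O(\lambda^{-\kappa_0})$, where $\kappa_0$ is fixed but the implied constant may depend on $g,i,j$.*

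*Then $f$ extends to a smooth function of moderate growth on $\mathcal F$ which satisfies (E1) everywhere.*

The proof occupies the rest of this section. The first step is to remove the dependence on $g$ in (E2).

**Lemma 4.3.** *There are constants $C,\kappa$ such that for every plane $W_0=L_i\oplus L_j$ as above, every lattice $\Lambda_0\subset W_0$ and every $h\in g\mathbf H_{ij}$,*
$$|f(h)|\le C\lambda(h)^{-\kappa}\big(1+\sup|f(h')|\big).$$
*Here $h'$ runs over the rational frames in $g\mathbf H_{ij}$ whose positive line $L\subset W_0$ has $\operatorname{vol}(\Lambda_0\cap L)\le C\operatorname{vol}(\Lambda_0)^{1/2}$. The same holds with the negative line in place of the positive one.*

*Proof.* In one factor $\sigma$ of $\mathbf H_{ij}$ consider
$$\beta(z)=(1-|z|^2)^{-1/2}\begin{pmatrix}1&z\\ \bar z&1\end{pmatrix},\qquad |z|\le\tfrac12 .$$
For a real number $k$ determined by $\chi$, condition (E1) says that $u(z)=(1-|z|^2)^{-k/2}f(h\beta(z))$ has $\partial u/\partial\bar z$ bounded uniformly in $h$ and $W_0$.

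Choose an integer $\kappa\ge\max(\kappa_0,0)$ with $(3/4)^{\kappa-k/2}\le1/4$. By (E2), $S=\sup|f|\lambda^\kappa$ is finite. Choose $h$ with $|f(h)|\lambda(h)^\kappa\ge S/2$.

*Case $\lambda(h)<1/4$.* Two distinct lines have covolumes whose product is at least $\operatorname{vol}(\Lambda_0)$. Passing to $h\beta(z)$ changes the covolume of a line by a factor at most $3$. So a single line $Ew$ realizes $\lambda(h\beta(z))$ for all $|z|\le1/2$. Its covolume is proportional to the squared majorant length of $w$ at $\sigma$.

Let $(w_1,w_2)$ be the coordinates of $w$ in the frame $h$ at $\sigma$, scaled to length $1$, and put $c=2\bar w_1w_2$. Then $|c|\le1$ and
$$\frac{\lambda(h\beta(z))}{\lambda(h)}=\frac{1+|z|^2-2\operatorname{Re}(cz)}{1-|z|^2}\ \ge\ \frac{|1-cz|^2}{1-|z|^2}.$$
The Cauchy–Pompeiu formula for $(1-cz)^{2\kappa}u(z)$ on $|z|\le1/2$ now gives
$$|f(h)|\le(3/4)^{\kappa-k/2}S\lambda(h)^{-\kappa}+C .$$
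Hence $S/2\le S/4+C$.

*Case $\lambda(h)\ge1/4$.* Every non-zero vector of $\Lambda_0$ has length $\gg\operatorname{vol}(\Lambda_0)^{1/4e}$ at $h$. The real rank is $4e$, so by Minkowski's second theorem the covering radius is $\ll\operatorname{vol}(\Lambda_0)^{1/4e}$. Approximate a large multiple of either frame vector by a lattice vector. For each $\epsilon>0$ this gives a rational frame $h'$ within distance $\epsilon$ of $h$ which satisfies the covolume bound with a constant $C_\epsilon$.

On the unit ball about $h$ we have $|f|\le CS$. Cauchy–Pompeiu in each factor gives $|f(h)-f(h')|\le C\epsilon^{1/2}(S+1)$. Since $S\le C|f(h)|$, a fixed small $\epsilon$ yields $S\le C(1+|f(h')|)$. ∎

Fix a Euclidean norm on $W_\infty$ and an $\mathcal O_E$-lattice $\Lambda\subset W$ on which the trace form is integral. For an $E$-line $L$, let $\|L\|$ be the length of a shortest non-zero vector of $\Lambda\cap L$. For a rational frame put $\operatorname{ht}(g)=\max_i\|L_i\|$.

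**Lemma 4.4.** *There are $C,c_1$ with $|f(g)|\le C\operatorname{ht}(g)^{c_1}$ for all rational frames $g$.*

*Proof.* Consider rational frames together with an ordering of their lines. Let $U_k$ be the sum of the first $k$ lines, and put
$$\Delta_k=\operatorname{vol}(\Lambda\cap U_k)\ge1,\qquad x_k=\log\Delta_k-\tfrac ks\log\Delta_s .$$
Thus $x_0=x_s=0$. Let $\mathsf m(t)$ be the supremum of $1+|f|$ over the ordered frames with sign pattern $+^a-^b$ or $-^b+^a$ and with $x_k\le tk(s-k)$ for all $k$.

This supremum is finite. Indeed, the lattices $\Lambda\cap L_i$ have bounded covolume. Their orthogonal sum therefore falls into finitely many isometry classes, each with finitely many integral overlattices. So only finitely many frames occur modulo $\Gamma$ and $T$.

Suppose the lines in positions $k$ and $k+1$ have opposite signs. Apply Lemma 4.3 to their sum, with $\Lambda_0$ the orthogonal projection of $\Lambda\cap U_{k+1}$. We have $\operatorname{vol}(\Lambda_0)=\Delta_{k+1}/\Delta_{k-1}$. With $y=\Delta_k/(\Delta_{k-1}\Delta_{k+1})^{1/2}$ we have
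$$\lambda\ge\min(y,y^{-1})\ge1/\max_l\Delta_l .$$
So, at the cost of a factor $C\max_l\Delta_l^\kappa$, we may pass to frames in which the two signs are interchanged, the $x_l$ with $l\ne k$ are unchanged, and
$$x_k\le\tfrac12(x_{k-1}+x_{k+1})+\log C .$$
If $t\ge2\log C$ and $x_l\le tl(s-l)$ for all $l$, the new $x_k$ is at most $t\,(k(s-k)-\frac12)$.

A sequence of $ab$ such interchanges turns either sign pattern into the other, and it uses every position $1\le k<s$. Hence $\mathsf m(t)\le e^{Ct}\,\mathsf m((1-2s^{-2})t)$ for large $t$. Iterating gives $\mathsf m(t)\le Ce^{C't}$. Finally, each $\Delta_k$ is bounded by a power of $\operatorname{ht}(g)$. ∎

**4.5.** We record two local estimates. Let $u$ be a continuous function on a ball $B(g,\rho)\subset\mathcal F$, with $\rho\le1$, which transforms by $\chi$ under $T$ and solves all the equations (E1) as a distribution.

Since $[D,\bar D]\in\operatorname{Lie}(T)_{\mathbb C}$ for each $D=D^\sigma_{ij}$, we have
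$$\Big(\Delta_T+\sum(D\bar D+\bar DD)\Big)u=\text{const}\cdot u+2\sum\bar D\Psi ,$$
where $\Delta_T$ is the Laplacian of $T$. The operator on the left is hypoelliptic [Hr]. So $u$ is smooth, and for $\rho=1$ and every $l$,
$$\|u\|_{C^l(B(g,1/2))}\le C_l\big(1+\sup\nolimits_{B(g,1)}|u|\big), \tag{2}$$
uniformly for $g$ in a compact set.

The Lie algebra of $\mathbf H$ is spanned by those of the $\mathbf H_{ij}$ and their brackets. So every element within $\epsilon^2$ of $1$ is a product of boundedly many elements of the $\mathbf H_{ij}$, each within $O(\epsilon)$ of $1$. Cauchy–Pompeiu along these subgroups gives
$$|u(g')-u(g)|\le C(\epsilon/\rho)^{1/2}\big(1+\sup\nolimits_{B(g,\rho)}|u|\big) \tag{3}$$
whenever $\operatorname{dist}(g,g')\le\epsilon^2$ and $\epsilon/\rho$ is small. This is uniform in $g$.

Assume $a\ge2$. For a totally positive $E$-line $L$ and $i\in\{1,2\}$, let $\mathcal F_{L,i}$ be the set of frames with $g_i\in L_\infty$. It is a coset of a fixed subgroup $(\mathrm U(1)\times\mathrm U(a-1,b))^\Phi$. So (2) and (3) hold on it, uniformly in $L$.

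**Lemma 4.6.** *Assume the bound of Lemma 4.4. If $f$ extends to a smooth solution of (E1) on $\mathcal F_{L,i}$, then $|f(g)|\le C(\|L\|\,\|g\|)^{c_2}$ there, with $C,c_2$ independent of $L$. If $f$ extends to a smooth solution on $\mathcal F$, then $|f(g)|\le C\|g\|^{c_2}$.*

*Proof.* We treat the first case; for the second omit $L$. Let $B$ be the closed unit ball about $g$ in $\mathcal F_{L,i}$. Approximate frame vectors by multiples of lattice vectors and apply Gram–Schmidt, starting with $L$. This shows that each point of $B$ is within $\epsilon^2$ of a rational frame in $\mathcal F_{L,i}$ of height polynomial in $\|L\|\|g\|/\epsilon$. At this frame $|f|\le C(\|L\|\|g\|/\epsilon)^{c_2}$, for some $c_2$.

Let $\rho$ be the distance to $\partial B$, and let $S$ be the maximum of $\rho^{c_2}|f|$ on $B$. On the ball of radius $\rho/2$ about a maximum point we have $|f|\le2^{c_2}S\rho^{-c_2}$. Use (3) there, with $\epsilon$ a fixed small multiple of $\rho$. We get
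$$S\rho^{-c_2}\le\tfrac12S\rho^{-c_2}+C(\|L\|\|g\|/\rho)^{c_2}.$$
This bounds $S$, and $|f(g)|\le S$. ∎

*Proof of Theorem 4.2.* By Lemmas 4.4 and 4.6 it suffices to prove the following, which we do by induction on $s$: a $T$-equivariant function on rational frames which satisfies (E1) on all rational cosets $g\mathbf H_{ij}$, and is polynomially bounded in the height, extends to a smooth solution on $\mathcal F$.

For $s=2$ this is the hypothesis. Let $s\ge3$. We assume $a\ge2$; otherwise argue with negative lines. By induction applied to $L^\perp$, the function $f$ extends to a smooth solution $f_{L,i}$ on each $\mathcal F_{L,i}$. By density, $f_{L,1}=f_{L',2}$ on $\mathcal F_{L,1}\cap\mathcal F_{L',2}$.

*The $f_{L,i}$ are locally uniformly bounded.* For compact $\Omega\subset\mathcal F$ put
$$S(N,\Omega)=1+\sup\{|f_{L,i}(g)|:\ i=1,2,\ \|L\|\le N,\ g\in\Omega\cap\mathcal F_{L,i}\}.$$
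Let $\delta$ be as in Lemma A.1, let $N$ be large, and put $\rho=N^{-\delta}$. Take $g\in\Omega\cap\mathcal F_{L,1}$ with $N^{1-\delta}<\|L\|\le N$; the case $i=2$ is symmetric.

For $y\in L_\infty^\perp$ near $g_2$, Gram–Schmidt applied to $(g_1,y,g_3,\dots)$ gives a frame $g(y)\in\mathcal F_{L,1}$. By Lemma 4.6 and (2), the function $\psi(y)=f_{L,1}(g(y))$ has derivatives of each order $l$ bounded by $C_lN^{c_2}$. So on the ball $B=B(g_2,\rho)$ it differs from a polynomial of bounded degree by $O(\rho)$. For such a polynomial $P$, Markov's inequality gives $\sup_B|\nabla P|\le C\rho^{-1}\sup_B|P|$. Therefore, for every $\rho^2$-dense subset $Z\subset B$,
$$1+|\psi(g_2)|\le(1+C\rho)\big(1+\sup\nolimits_Z|\psi|\big). \tag{4}$$

By Lemma A.1 we can take $Z$ to consist of points $y=N^{-1-3\delta}x$ with $x\in\Lambda$, such that $\Lambda\cap x^\perp$ has covering radius at most $N^{1-5\delta}$. For such $y$, the line $L'=Ex$ has $\|L'\|\le N^2$, and $\psi(y)=f_{L',2}(g(y))$.

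Apply (4) again, now to $f_{L',2}$ and the first vector of $g(y)$. This time take for $Z$ the points of $N^{-1+2\delta}(\Lambda\cap x^\perp)$ in the ball. They span lines $L''$ with $\|L''\|\le N^{1-\delta}$. Hence
$$S(N,\Omega)\le(1+CN^{-\delta})\,S(N^{1-\delta},\Omega'),$$
where $\Omega'$ is the $CN^{-\delta}$-neighborhood of $\Omega$.

The constants are uniform while these sets stay in a fixed compact set. Iterate until $N$ drops below a large constant $N_0$. The sum of the numbers $N^{-\delta}$ that occur is $O(N_0^{-\delta})$. Therefore $S(N,\Omega)$ is bounded independently of $N$. By (2), the $f_{L,i}$ are uniformly Lipschitz on compact sets.

*Continuity.* Let $g,g'\in\Omega$ be rational frames at distance at most $\epsilon^2$, with lines $L_i$ and $L'_i$. Choose $x\in L_2^\perp$ within $\epsilon^2$ of $g_1+\epsilon g_s$. Since $(x-g_1')/\epsilon=g_s+O(\epsilon)$, the plane $Ex+L_1'$ is $O(\epsilon)$-close to the span of $g_1$ and $g_s$. Its orthogonal complement therefore contains an $E$-line $L^*$ which is $O(\epsilon)$-close to $L_2$.

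We can thus join $g$ to $g'$ through frames within $O(\epsilon)$ of $g$ whose first two lines are successively
$$(L_1,L_2),\quad(Ex,L_2),\quad(Ex,L^*),\quad(L_1',L^*),\quad(L_1',L_2').$$
Consecutive frames lie in a common $\mathcal F_{L,i}$. Hence $|f(g)-f(g')|=O(\epsilon)$.

So $f$ extends continuously to $\mathcal F$. Equation (E1) holds on a dense set of cosets of $\mathbf H_{ij}$, and therefore on $\mathcal F$ as an equation of distributions. By 4.5 the extension is smooth. ∎

## 5. The arithmetic of theta forms

**5.1.** Let $W$ be as in 4.1, with $a,b\ge0$. We consider the dual pair $\mathrm U(V^\sigma)\times\mathrm U(W)$ for $\sigma\in\Phi$, with splitting character $\mu^{a-b}$ on the first factor and $\mu^n$ on the second.

At the place $\sigma$, the Fock model consists of the polynomials in $z_{ki}$ and $y_i$, where $1\le k\le d$ and $1\le i\le s$ (see [BMM], [KM]). In the following formulas $i\le a<j$:
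$$D^\sigma_{ij}=y_iy_j-\sum_k\partial_{z_{ki}}\partial_{z_{kj}},\qquad\bar D^\sigma_{ij}=\sum_kz_{ki}z_{kj}-\partial_{y_i}\partial_{y_j},$$
$$\partial=\sum_k\mathsf e_k\Big(\sum_iz_{ki}y_i-\sum_j\partial_{z_{kj}}\partial_{y_j}\Big),\qquad\bar\partial=\sum_k\bar{\mathsf e}_k\Big(\sum_jz_{kj}y_j-\sum_i\partial_{z_{ki}}\partial_{y_i}\Big).$$
Here $\mathsf e_1,\dots,\mathsf e_d$ is an orthonormal basis of $(1,0)$-covectors at the base point of $\mathbb D$. The one-forms
$$\varphi_i=\sum_kz_{ki}\mathsf e_k,\qquad\varphi_j=\sum_kz_{kj}\bar{\mathsf e}_k$$
are closed and $\mathrm U(d)\times\mathrm U(1)$-invariant in the Fock model of the respective line. In the Fock model of a plane of signature $(1,1)$ we find
$$D^\sigma_{ij}(\varphi_i\wedge\varphi_j)=y_iy_j\,\varphi_i\wedge\varphi_j-\sum_k\mathsf e_k\wedge\bar{\mathsf e}_k=\partial\bar\partial\,1. \tag{5}$$
At the other real places $\sigma'$ we always use the vector $1$. It is invariant under $\mathrm U(n)$ and is killed by the $D^{\sigma'}_{ij}$.

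**5.2.** The finite part $S_W$ of the Weil representation is a module for $G\times\mathrm U(W)(\mathbb A_{F,f})$ which does not depend on $\sigma$. A frame $g$, a Fock vector $P$ and a vector $\phi\in S_W$ define a theta series $\theta^\sigma_g(P,\phi)$ on $\mathrm U(V^\sigma)$. If $P$ is an invariant form, this is a differential form on $X_\sigma$. For $h\in\mathbf H$ and $\gamma\in\mathrm U(W)(F)$,
$$\theta^\sigma_{gh}(P,\phi)=\theta_g^\sigma(hP,\phi),\qquad\theta^\sigma_{\gamma g}(P,\gamma\phi)=\theta^\sigma_g(P,\phi).$$

For each pair $(W,\sigma)$, the kernel $\theta^\sigma$ is determined up to one scalar. If $W=W'\oplus W''$, there is an isomorphism $S_W\cong S_{W'}\otimes S_{W''}$ of Heisenberg modules, unique up to a scalar. It is equivariant for $G$, and it identifies $\theta^\sigma_{(g',g'')}$ with a constant multiple of $\theta^\sigma_{g'}\theta^\sigma_{g''}$.

**Proposition 5.3.** *The scalars can be chosen such that the following hold.*

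1. *If $W$ is a totally positive (resp. negative) line with frame $g$, there is a $G$-map $t_g:S_W\to H^+$ (resp. $H^-$) with $\theta^\sigma_g(\varphi_1,\phi)=t_g(\phi)_\sigma$ for all $\sigma\in\Phi$.*
2. *If $a,b\ge1$ and $g$ is a rational frame, there is an isomorphism $S_W\cong\bigotimes S_{L_i}$ under which $\theta^\sigma_g=\prod_i\theta^\sigma_{g_i}$ for all $\sigma\in\Phi$.*

*Proof.* Fix $\sigma_0\in\Phi$. We regard $\operatorname{NS}(X)\otimes\mathbb C$ as a subspace of each $H^2(X_\sigma,\mathbb C)$.

1. By Theorem 2.2 we have $\theta_g^\sigma(\varphi_1,\phi)=t^\sigma(\phi)_\sigma$ for non-zero $G$-maps $t^\sigma:S_W\to H^\pm$. We must show that these maps are proportional. Let $L$ be totally positive, and let $t^\sigma$ and $t'^\sigma$ belong to $L$ and $-L$.

For the split plane $L\oplus-L$, the form $\varphi_1\wedge\varphi_2$ is the Kudla–Millson form [BMM, section 5]. By [KM], the class of its theta series is a non-zero multiple of the generating series of special divisors. These divisors are defined over $E$ and do not depend on $\sigma$ [L1, section 3A]. So there is $c\ne0$ with
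$$\ell\big(t^\sigma(\phi)\otimes t'^\sigma(\phi')\big)=c\,\ell\big(t^{\sigma_0}(\phi)\otimes t'^{\sigma_0}(\phi')\big)\quad\text{in }\operatorname{NS}(X)\otimes\mathbb C$$
for all $\phi,\phi'$.

Decompose $H^\pm$ under the center of $G$. The $\chi$-quotient of $S_L$ is irreducible and $H^+$ is multiplicity free. So the $\chi$-components of $t^\sigma$ and $t^{\sigma_0}$ are multiples $x_\chi$ and $y_\chi$ of a single map. Define $x'_{\chi'},y'_{\chi'}$ likewise.

Acting on $\phi$ and $\phi'$ separately by the group ring of the center, we can isolate any pair $(\chi,\chi')$. Lemma 2.5 then gives $x_\chi x'_{\chi'}=c\,y_\chi y'_{\chi'}$ for all pairs. Hence $x$ is proportional to $y$, and $x'$ to $y'$.

2. Scale the isomorphism so that the identity holds for $\sigma_0$. Then $\theta^\sigma_g=c_\sigma(g)\prod\theta^\sigma_{g_i}$ with $c_\sigma(g)\ne0$. By transport of structure, $c_\sigma$ is invariant under $\mathrm U(W)(F)$. We must show that it is constant.

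Let $W$ be a plane. For rational $g$, the class of $\theta^\sigma_g(\varphi_1\wedge\varphi_2,\phi)$ in $\operatorname{NS}(X)\otimes\mathbb C$ is $c_\sigma(g)$ times the corresponding class for $\sigma_0$. Both classes are continuous in $g$, and they are non-zero for suitable $\phi$ by Lemma 2.5. So $c_\sigma$ is continuous on the rational frames. The orbits of $\mathrm U(W)(F)$ are dense, so $c_\sigma$ is constant.

For general $W$, it follows that $c_\sigma$ is constant on the rational frames in each coset $g\mathbf H_{ij}$. By Theorem 4.2 with $\Psi=0$, it extends continuously to $\mathcal F$. The extension is invariant under all $\mathbf H_{ij}$, and these generate $\mathbf H$. ∎

For a rational frame $g$ we now define
$$t_g:S_W\to\mathcal E^{a,b},\qquad t_g(\phi_1\otimes\dots\otimes\phi_s)=t_{g_1}(\phi_1)\wedge\dots\wedge t_{g_s}(\phi_s).$$
It satisfies $t_{\gamma gt}(\gamma\phi)=\chi(t)\,t_g(\phi)$ for $\gamma\in\mathrm U(W)(F)$ and $t\in T$, where $\chi$ is the character of $T$ on the Fock vector $\varphi_1\otimes\dots\otimes\varphi_s$.

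**Proposition 5.4.** *Let $n\ge4$, and let $W_0$ have signature $(1,1)$. If a linear combination $r$ of elements $t_h(\phi)$, with $h$ rational frames of $W_0$, has $\ell(r)=0$ in $\operatorname{NS}(X)\otimes\mathbb C$, then $\ell(r)=0$.*

*Proof.* The $\ell(r)$ in question form a $G$-submodule $R\subset\operatorname{Pic}^0(X)\otimes\mathbb C$, which is a subquotient of a sum of copies of $S_{W_0}$. Suppose $R^K\neq0$, and choose a split place $v$ at which $K$ is hyperspecial.

The spherical Hecke algebra at $v$ acts on $R^K$ through its image in $\operatorname{End}H^1(X_{K,\sigma},\mathbb C)$. So $R$ has an irreducible spherical $\mathrm{GL}_n(F_v)$-subquotient with the Satake parameter of a constituent of $H^1$. By 2.1, its real exponents are $0$ and $\frac{n-2}2,\frac{n-4}2,\dots,-\frac{n-2}2$.

On the other hand, the factor of $S_{W_0}$ at $v$ is the Schwartz space of $n\times2$ matrices, with the unitarily normalized action. Filter it by rank. The graded piece of rank $j\le2$ is induced from a representation of $\mathrm{GL}_j\times\mathrm{GL}_{n-j}$ on which the second factor acts by $|\det|^{j/2-1}$. So every irreducible subquotient has the exponent $\frac{n-3}2$, up to sign. For $n\ge4$ this number is not in the list above. ∎

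## 6. Non-vanishing of the theta lift

**6.1.** From now on $(a,b)=(p+1,q+1)$, so that $s=n+1$. For $i\le a<j$, let $\nu_{ij}$ be the wedge product of the $\varphi_k$ with $k\ne i,j$, multiplied by the sign of the permutation that moves $i,j$ to the front. It is an invariant form of type $(p,q)$. For a harmonic $(q,p)$-form $\omega_\sigma$ on $X_\sigma$ and $\phi\in S_W$ put
$$\Psi^\sigma_{ij}(g)=\int_{X_\sigma}\theta^\sigma_g(\nu_{ij},\phi)\wedge\omega_\sigma . \tag{6}$$

**Proposition 6.2.** *Let $\pi$ satisfy (a) and (b). There is a space $W$ of signature $(p+1,q+1)$ such that, whenever $\bar\omega_\sigma\in H^{p,q}_{\rm prim}(X_\sigma)[\pi]$:*

1. *the $\Psi^\sigma_{ij}$ are cusp forms;*
2. *$\sum_{i,j}\bar D^\sigma_{ij}\Psi^\sigma_{ij}=0$;*
3. *if $\omega_\sigma\ne0$, then $\Psi^\sigma_{as}\neq0$ for some $\phi$.*

*Proof.* We first choose $W$. At a split place, $\pi_v$ has a non-zero theta lift to dimension $n+1$. At a non-split finite place, the first occurrences of $\pi_v$ in the two Witt towers have sum $2n+2$ [SZ]. So $\pi_v$ lifts to at least one space of dimension $n+1$, and for almost all $v$ it lifts to the unramified one. At the place in (b) it lifts to both. We can therefore satisfy the product formula and find $W$, of the required signature, to which $\pi$ lifts at all finite places.

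1. By (b), the global lifts to the smaller members of the Witt tower of $W$ vanish. So the lift to $W$ is cuspidal.

2. Since $\nu_{ij}$ does not involve the $y$'s,
$$\sum_{i,j}\bar D^\sigma_{ij}\nu_{ij}=\sum_{i,j}\sum_kz_{ki}z_{kj}\,\nu_{ij}.$$
Up to a constant, this is the contraction of the $(d+2)$-form $\varphi_1\wedge\dots\wedge\varphi_s$ with the Kähler form. Such a contraction is divisible by the Kähler form. Its product with the primitive $d$-form $\omega_\sigma$ is therefore zero.

3. The form $\bar\omega_\sigma$ defines an embedding $\iota$ of $\pi_\infty$ into the automorphic forms on $\mathrm U(V^\sigma)$. Here $\pi_\infty$ is trivial at the definite places, and at $\sigma$ it is the discrete series with cohomology of type $(p,q)$. Its lowest $K$-type $\tau$ is the primitive part of $\bigwedge^p\mathfrak p^+\otimes\bigwedge^q\mathfrak p^-$.

This discrete series is the theta lift of a holomorphic discrete series of $\mathrm U(p,q)$ ([Li], [Pa]; see also [BMM]). By persistence it also occurs for $\mathrm U(p+1,q+1)$. At the definite places the trivial representation occurs, by 5.1. So all local lifts of $\pi_\infty\otimes\pi$ to $W$ are non-zero.

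We use the criterion of Gan, Qiu and Takeda [GQT] for $\dim W=n+1$. It says that if the lifts to the smaller members of the tower vanish and all local lifts are non-zero, then the twisted standard $L$-function is holomorphic at $1$, and the global lift is non-zero provided the value at $1$ is non-zero.

Local $L$-factors have no zeros. By (a) and [JS], the partial $L$-function does not vanish at $1$. So every automorphic realization of $\pi_\infty\otimes\pi$ has non-zero lift. Consequently, for some $\phi$, the equivariant maps $B_g$ from the Fock module to $\pi_\infty$ defined by
$$\langle B_g(P),x\rangle=\int\theta^\sigma_g(P,\phi)\,\overline{\iota(x)}$$
are not all zero.

Next we use Howe's theorem [Ho, sections 3 and 4]. Take a $K$-type of $\pi_\infty$ that occurs in the Fock module in the least possible degree. Then the polynomials of this type and degree form an irreducible module for the two maximal compact subgroups, and they generate the maximal $\pi_\infty$-isotypic quotient.

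By [VZ], the $\mathrm U(d)$-highest weight of any $K$-type of $\pi_\infty$ has $p$ entries $\ge1$ and $q$ entries $\le-1$. So it cannot occur in degree less than $d$. On the highest weight vector of $\tau$, the form $\nu_{as}$ takes the non-zero value
$$\pm\det(z_{ki})_{k\le p,\ i\le p}\cdot\det(z_{kj})_{k>p,\ a<j<s},$$
which has degree $d$. Thus $\nu_{as}(\tau)$, together with the vector $1$ at the definite places, generates the maximal $\pi_\infty$-isotypic quotient.

The common kernel of the $B_g$ is stable under both members of the dual pair. So some $B_g$ is non-zero on $\nu_{as}(\tau)$. Since $\tau$ has multiplicity one in $\pi_\infty$, this means $\Psi^\sigma_{as}(g)\ne0$. ∎

## 7. The Beilinson regulator of Shimura varieties of unitary type

**Main Theorem 7.1.** *Let $n\ge4$, $p\ge q\ge0$, $p+q=d$ and $m=p-q$. Let $\pi$ satisfy conditions (a) and (b) of the introduction.*

1. *The Massey products project onto $\bigoplus_{\sigma\in\Phi}H^{p,q}_{\rm prim}(X_\sigma)[\pi]$.*
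2. *For every $K$, the regulator maps $\mathrm{CH}^{p+1}(X_K\times A^m,1)\otimes\mathbb C$ onto $\bigoplus_{\sigma\in\Phi}H^{p,q}_{\rm prim}(X_{K,\sigma})[\pi]\otimes\bar\eta_\sigma^{\boxtimes m}$.*
3. *Assuming only (a), the regulator over $\bar E$ maps onto each single summand.*

*Proof.* STEP 1: *A linear form.* Suppose that 1. fails. The image of the Massey products is then a proper submodule of an admissible $G$-module. So there is a non-zero tuple $(\omega_\sigma)$ of harmonic forms, with $\bar\omega_\sigma\in H^{p,q}_{\rm prim}(X_\sigma)[\pi]$, such that $\sum_\sigma\int\nu_\sigma\wedge\omega_\sigma=0$ for every Massey product $\nu$.

By Definition 2.4, this means that there is a linear form $\mathcal L$ on $\mathcal E^{p+1,q+1}$ with
$$\mathcal L(r\wedge\xi)=\sum_\sigma\int_{X_\sigma}u_\sigma\,\xi_\sigma\wedge\omega_\sigma \tag{7}$$
for all relations $(r,u)$ and all $\xi\in\mathcal E^{p,q}$. Taking $r=0$ shows that $\xi_\sigma\wedge\omega_\sigma$ integrates to zero against every locally constant function.

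Choose $W$ by Proposition 6.2, and choose $\phi\in S_W$ such that the functions (6) are not all zero. For rational frames $g$ put
$$f(g)=\mathcal L(t_g(\phi)).$$
This function transforms by $\chi$ under $T$ and is invariant under an arithmetic group $\Gamma$ fixing $\phi$.

STEP 2: *The function $f$ satisfies (E1) and (E2).* Fix a rational frame $g$ and indices $i\le a<j$, and put $W_0=L_i\oplus L_j$. By 5.2 and Proposition 5.3, there are finitely many $\phi_k\in S_{W_0}$ and $\xi_k\in\mathcal E^{p,q}$ such that
$$t_h(\phi)=\sum_kt_h(\phi_k)\wedge\xi_k,\qquad\theta^\sigma_h(\nu_{ij},\phi)=\sum_k\theta^\sigma_h(1,\phi_k)\,\xi_{k,\sigma}. \tag{8}$$
The first identity holds for rational $h\in g\mathbf H_{ij}$ and the second for all $h\in g\mathbf H_{ij}$. On the right hand sides, $h$ is regarded as a frame of $W_0$.

Put $\Theta^\sigma_k(h)=\theta^\sigma_h(\varphi_i\wedge\varphi_j,\phi_k)$. For rational $h$ this is $t_h(\phi_k)_\sigma$. For a closed $(1,1)$-form $\Theta$, let $\mathsf G\Theta$ be the function with mean zero on each component such that $\Theta-\partial\bar\partial\,\mathsf G\Theta$ is harmonic. Define a smooth function on $g\mathbf H_{ij}$ by
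$$f_0(h)=\sum_{k,\sigma}\int_{X_\sigma}\mathsf G\Theta_k^\sigma(h)\;\xi_{k,\sigma}\wedge\omega_\sigma .$$

Let $\sum_lc_l[h_l]$ be a finite combination of rational frames such that $\sum_lc_l\Theta^\sigma_k(h_l)$ is exact for all $k$ and $\sigma$. By Proposition 5.4, the element $r_k=\sum_lc_lt_{h_l}(\phi_k)$ and the functions $\mathsf Gr_{k,\sigma}$ form a relation. By (7) and (8),
$$\sum_lc_lf(h_l)=\sum_lc_lf_0(h_l).$$
Hence, on rational frames, $f-f_0$ is a linear function of the cohomology classes $[\Theta^\sigma_k(h)]$. These classes lie in a finite-dimensional space, because the $\phi_k$ have a common level. This gives a smooth extension of $f$ to $g\mathbf H_{ij}$.

By (5) we have $D^\sigma_{ij}\Theta^\sigma_k(h)=\partial\bar\partial\,\theta^\sigma_h(1,\phi_k)$, while $D^\sigma_{ij}\Theta^{\sigma'}_k=0$ for $\sigma'\neq\sigma$. So $D^\sigma_{ij}$ kills the cohomology classes, and $D^\sigma_{ij}\mathsf G\Theta^\sigma_k(h)$ differs from $\theta^\sigma_h(1,\phi_k)$ by a locally constant function. By STEP 1 and (8) we get $D^\sigma_{ij}f=\Psi^\sigma_{ij}$. This is (E1).

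Finally, $f$ is a sum of integrals of the $\Theta^\sigma_k(h)$ against fixed smooth forms on compact manifolds. If $W_0$ is anisotropic, these theta series are bounded. Otherwise they are $O(\prod_\sigma\operatorname{Im}(\tau_\sigma)^{n/2})=O(\lambda^{-n/2})$ on Siegel sets, in the usual upper half plane coordinates $\tau_\sigma$. So (E2) holds with $\kappa_0=n/2$.

STEP 3: *Proof of 1.* The $\Psi^\sigma_{ij}$ are cusp forms. They are therefore bounded, and they decrease rapidly together with their derivatives. By Theorem 4.2, $f$ extends to a smooth function of moderate growth on $\Gamma\backslash\mathcal F$ with $D^\sigma_{ij}f=\Psi^\sigma_{ij}$. Integration by parts and Proposition 6.2, 2. give, for every $\sigma$,
$$\sum_{i,j}\|\Psi^\sigma_{ij}\|^2=\sum_{i,j}\langle D^\sigma_{ij}f,\Psi^\sigma_{ij}\rangle=-\Big\langle f,\sum_{i,j}\bar D^\sigma_{ij}\Psi^\sigma_{ij}\Big\rangle=0 .$$
This contradicts the choice of $\phi$.

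STEP 4: *Proof of 2.* By 1. and Theorem 3.3, every class in the target is the projection of a regulator at some level $K'\subset K$. Push the cycle forward to level $K$ and divide by the degree.

STEP 5: *Proof of 3.* Let $v$ be an inert place at which all data are unramified. Choose a finite order automorphic character $\zeta$ of $\mathrm U(1)$ which is trivial at infinity and non-trivial at $v$. Then $\pi'=\pi\otimes(\zeta\circ\det)$ satisfies (a).

It also satisfies (b). Its cuspidal support at $v$ consists of ramified characters of $E_v^\times$ and, for odd $n$, a non-trivial character of $\mathrm U(1)$. By Kudla's theorem on cuspidal supports [MVW, chapter 3], the support of a lift from dimension $n-1$ which is a subquotient of a principal series contains either an unramified twist of the splitting character or the trivial character of $\mathrm U(1)$. So $\pi'_v$ is not such a lift.

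Consider the image in $H^{p,q}_{\rm prim}(X_\sigma)$ of the regulators over $\bar E$, at all levels. It is $G$-stable, so by 2. it contains the $\pi'$-isotypic part. It is also stable under multiplication by locally constant functions, because the components are defined over $\bar E$. Multiplying by $\zeta^{-1}\circ\det$ shows that it contains the $\pi$-isotypic part. We descend to level $K$ as in STEP 4. ∎

## Appendix A. A lemma on Hermitian lattices

We use the notation of section 4.

**Lemma A.1.** *Let $s\ge3$. There is $\delta>0$ with the following property. Let $Y\subset W_\infty\setminus\{0\}$ be compact and $N$ large in terms of $Y$. Let $L$ be a non-isotropic $E$-line with $N^{1-\delta}<\|L\|\le N$, and let $y\in Y\cap L_\infty^\perp$. Then there is $x\in\Lambda\cap L^\perp$ with $\|x-N^{1+3\delta}y\|=O(N)$ such that $\Lambda\cap x^\perp$ has covering radius at most $N^{1-5\delta}$.*

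*Proof.* Let $w$ be a shortest non-zero vector of $\Lambda\cap L$, and let $(b_k)$ be a $\mathbb Z$-basis of $\Lambda$. The vectors $(b_k,w)b_l-(b_l,w)b_k$ span $L^\perp$ and have bounded denominators. So $\Lambda_L=\Lambda\cap L^\perp$ has a basis of vectors of length $O(N)$. Being the kernel of $2e$ integral linear forms of size $O(N)$, it has covolume $O(N^{2e})$.

Let $U$ be the $E$-span of the vectors of $\Lambda_L$ of length at most $N^{2/3}$. It has codimension at most $1$ in $L^\perp$. Otherwise $4e$ successive minima would exceed $N^{2/3}$, contradicting Minkowski's second theorem.

Choose an $E$-basis $w_1,\dots,w_l$ of $U$ among these short vectors. Choose $x_0\in\Lambda_L$ within $O(N)$ of $N^{1+3\delta}y$ such that $Ex_0+U=L^\perp$. All points of the grid
$$x=x_0+\sum_kn_kw_k,\qquad n_k\in\mathbb Z,\quad0\le n_k\le N^{1/3},$$
are within $O(N)$ of $N^{1+3\delta}y$, and together they span $L^\perp$ over $E$.

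Let $\Lambda^\vee$ be the dual of $\Lambda$ for the trace form. Call an $E$-plane *small* if it has a basis $x',u\in\Lambda^\vee$ with $\|x'\wedge u\|\le N^{9\delta}$. There are $O(N^{9c\delta})$ small planes, where $c=\dim_{\mathbb Q}\bigwedge^2_EW$. Fix $\delta$ with $9c\delta<1/3$.

No small plane contains $L^\perp$. Indeed, this would force $s=3$ and $\|L\|=O(N^{9\delta})$. So each small plane contains a proportion $O(N^{-1/3})$ of the grid, and some grid point $x$ lies in no small plane.

The dual of $\Lambda\cap x^\perp$ is the image of $\Lambda^\vee$ in $W_\infty/E_\infty x$. The image of any $u\in\Lambda^\vee\setminus Ex$ has length
$$\gg\|x\wedge u\|/\|x\|\gg N^{6\delta-1}.$$
By the transference theorem, $\Lambda\cap x^\perp$ has covering radius $O(N^{1-6\delta})$. ∎
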